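\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\wrho}{\widehat{\rho}}

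\title[Deciding the Noetherian property]{On deciding whether a symbolic Rees algebra is Noetherian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An ideal with Noetherian symbolic Rees algebra has rational resurgence, by a theorem of DiPasquale and Drabkin. We study the hypothesis and the conclusion of this theorem algorithmically. First, we show that the hypothesis is undecidable: for homogeneous prime ideals in a fixed polynomial ring, in any characteristic, the Noetherian property of the symbolic Rees algebra is equivalent to the halting problem. Consequently the generating degree of a Noetherian symbolic Rees algebra has no computable bound, and no algorithm recognizes Mori dream spaces among rational varieties of Picard number two. Second, we show that whenever the hypothesis holds, the resurgence can be computed exactly. We pass from geometry to prime ideals by showing that the symbolic powers of a general link of a smooth variety are governed by the twisted pluricanonical forms of that variety.
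\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be a nonzero proper ideal of $R=K[x_0,\ldots,x_N]$. Its \textit{symbolic powers} $I^{(m)}=\bigcap_{P\in\mathrm{Ass}(I)}(I^mR_P\cap R)$ fit together into the \textit{symbolic Rees algebra}
\[
R_s(I)=\bigoplus_{m\ge 0}I^{(m)}t^m\subset R[t].
\]
This ring is Noetherian exactly when finitely many symbolic powers generate all the others. Cowsik~\cite{Cow} asked if this always happens for prime ideals, and Roberts~\cite{Rob} showed that it does not. Counterexamples are now known among space monomial curves~\cite{GNW} and over every field~\cite{ST}. In the other direction, $R_s(I)$ is Noetherian for monomial ideals~\cite{HHT}, and there are criteria for space curves due to Huneke~\cite{Hun} and Cutkosky~\cite{Cut}. No general method for telling the two cases apart has been found.

One reason to want such a method is the containment problem. The \textit{resurgence}~\cite{BH} and the \textit{asymptotic resurgence}~\cite{GHV} of $I$ are
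\[
\rho(I)=\sup\left\{\tfrac{s}{r}\,\middle|\, I^{(s)}\not\subset I^r\right\},\qquad
\wrho(I)=\sup\left\{\tfrac{s}{r}\,\middle|\, I^{(sm)}\not\subset I^{rm}\text{ for all }m\gg0\right\}.
\]
DiPasquale and Drabkin~\cite{DD} prove that both are rational if $R_s(I)$ is Noetherian, and they give a formula for $\wrho(I)$ which takes the generating degree of $R_s(I)$ as input. Some hypothesis is needed here: by~\cite{BH}, irrational resurgences follow from Nagata's conjecture, a proof of which has recently appeared~\cite{OAI,Tev}. (The other question studied in~\cite{DD}, expected resurgence, is answered for radical ideals in~\cite{BHM}.) As is noted in~\cite{DD}, the Noetherian hypothesis is hard to check.

Our first problem is whether it can be checked at all, and our main result is that it cannot. In Theorem~\ref{thm:Main} we fix $N$ and compute, from any Turing machine, a homogeneous prime ideal $P\subset K[x_0,\ldots,x_N]$ such that \textit{$R_s(P)$ is Noetherian if and only if the machine halts}. It follows that the generating degree has no computable bound (Corollary~\ref{cor:NoBound}) and that Mori dream spaces cannot be recognized algorithmically (Corollary~\ref{cor:MDS}). For rings of this kind there are procedures which stop if and only if the ring is finitely generated; see Derksen and Kemper~\cite{DK}. Our theorem shows that they cannot be completed to a test.

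Our second problem is to compute the resurgence when $R_s(I)$ is Noetherian. The method of~\cite{DD} does this once a failure $I^{(s)}\not\subset I^r$ with $s/r>\wrho(I)$ is in hand, but it does not detect whether there is one. Theorem~\ref{thm:Algorithm} supplies this step.

The proof of Theorem~\ref{thm:Main} has three parts. We first turn a Diophantine equation into the question of whether an orbit of a matrix group lies in a half-space. This uses the familiar positivity of reflection groups due to Tits and Vinberg; a related undecidability result for invariant cones of finite sets of matrices is due to Protasov~\cite{Pro}. We then realize the group as monodromy around a graph of rational curves in a blowup of projective space. Near these curves, sections of line bundles are series summed over orbits, as in the constructions of Mumford~\cite{Mum} and Tsuchihashi~\cite{Tsu}. Finally we convert section rings into symbolic Rees algebras. The closest earlier work here is that of Sannai and Tanaka~\cite{ST}, who use a very ample divisor on an embedded variety to transfer the \textit{failure} of finite generation to a prime ideal. We must transfer finite generation as well, and we do so by linkage.

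The paper is organized as follows. Section~\ref{sec:Link} treats linkage. In Section~\ref{sec:Cones} we construct the matrix group and an associated convex cone, and in Section~\ref{sec:Sections} we show that this cone controls a section ring. We deduce our results on symbolic Rees algebras and resurgence in Section~\ref{sec:Main}, and close with some remarks in Section~\ref{sec:Remarks}.

\section{Symbolic powers of a general link}\label{sec:Link}

Throughout, $K$ is $\Q$ or the algebraic closure of a finite field, and varieties are geometrically integral. Over these fields one can compute Gr\"obner bases, primary decompositions, normalizations, blowups, and coherent cohomology. When we choose something \textit{general} or \textit{sufficiently large}, the properties we require can be confirmed by a finite computation, so a valid choice can be found by search.

For a smooth variety $V\subset\PP^N$ put
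\[
B(V)=\bigoplus_{m\ge0}B_m,\qquad B_m=\bigoplus_{d\in\Z}H^0(V,\omega_V^m(d)).
\]

\begin{theorem}\label{thm:Link}
Suppose $V\subset\PP^N$ is a smooth variety of positive dimension and codimension $c\ge2$, with ideal $Q$. Let $\ff=(f_1,\ldots,f_c)$, where the $f_i\in Q$ are general forms of degree $k\gg0$. Then $P=\ff:Q$ is prime, and there is a map of graded rings $R_s(P)\to B(V)$ which induces isomorphisms
\[
P^{(m)}/\ff P^{(m-1)}\cong B_m\quad\text{for all }m\ge1.
\]
In particular $R_s(P)$ is Noetherian if and only if $B(V)$ is finitely generated.
\end{theorem}

\begin{proof}
Write $\cF,\cP,\cQ$ for the ideal sheaves of $\ff,P,Q$, and put $\cE=\omega_V^{-1}((c-1)k-N-1)$. We use the following properties of the $f_i$.
\begin{enumerate}
\item They form a regular sequence, and $\ff=P\cap Q$ with $P\neq Q$ prime.
\item The map $\OO_V(-k)^c\to\cQ/\cQ^2$ has rank at least $c-1$ outside a subset of codimension at least two in $V$.
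\item $\cE$ is very ample, and $H^i(\cE^j)=H^i(T_V\otimes\cE^j)=0$ for $i>0$ and $1\le j\le\dim V$.
\end{enumerate}
For $k\gg0$ the forms in $Q_k$ embed $\PP^N\setminus V$ and generate $(\cQ/\cQ^2)(k)$. So (1) follows from Bertini's theorem and (2) from a dimension count. Property (3) follows from Fujita's vanishing theorem~\cite{Fuj}, which says that Serre vanishing is uniform under twisting by nef line bundles. By Castelnuovo--Mumford regularity the vanishing in (3) then holds for all $j\ge1$.

Near a point of $V$ write $\cQ=(q_1,\ldots,q_c)$ and $f=Aq$ for a square matrix $A$. Then $\cP=(\cF,\delta)$, where $\delta=\det A$~\cite[Corollary~2.3.10]{BrH}. Thus $\cP\OO_V=\OO_V(-D)$ for a divisor $D$, and $\OO_V(-D)\cong\omega_V(N+1-ck)$. We identify $B_m$ with $\bigoplus_dH^0(\OO_V(-mD)(d))$.

Let $Y$ be the blowup of $\cP$, with exceptional divisor $E$. The $f_i$ are sections of $\OO_Y(-E)(k)$; let $\cJ$ be the ideal of their zero scheme. This scheme lies over $V$, in the charts with coordinates $y_i=f_i/\delta$. There $q=\mathrm{adj}(A)y$, and $\delta$ is a unit at the generic point of $V$. Hence the zero scheme maps isomorphically to $V$. It is smooth of codimension $c$ and cut out by $c$ equations, so $Y$ is smooth along it and $\cJ^j/\cJ^{j+1}$ is a sum of copies of $\cE^j$. We claim that the natural map
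\begin{equation}\label{eq:thick}
\cP^m/\cF^m\longrightarrow\OO_Y(-mE)\otimes\OO_Y/\cJ^m
\end{equation}
of sheaves supported on $V$ is an isomorphism. For $0\le j<m$, the sheaf $\cF^j\cP^{m-j}/\cF^{j+1}\cP^{m-j-1}$ is killed by $\cQ$ and is locally generated by the elements $f^\alpha\delta^{m-j}$ with $|\alpha|=j$. These map to the $\OO_V$-basis $y^\alpha\delta^m$ of $\OO_Y(-mE)\otimes\cJ^j/\cJ^{j+1}$. This proves the claim, and also shows
\begin{equation}\label{eq:graded}
\cF^j\cP^{m-j}/\cF^{j+1}\cP^{m-j-1}=\bigoplus_{|\alpha|=j}f^\alpha\cdot\OO_V(-(m-j)D)(-jk).
\end{equation}

Next we show $\cP^{(m)}=\cP^m$. This holds wherever $\cP$ is a complete intersection, hence off $V$ and wherever $A$ has rank at least $c-1$. By (2), the cokernel of $\cP^m/\cF^m\subset\cP^{(m)}/\cF^m$ is supported in codimension at least two in $V$. At a generic point of this support the first sheaf has depth at least two by~\eqref{eq:graded}. The second has positive depth, since it lies in the Cohen--Macaulay sheaf $\OO/\cF^m$. So the cokernel is zero. Therefore $P^{(m)}=\bigoplus_dH^0(\cP^m(d))$, and restriction to $V$ defines $R_s(P)\to B(V)$.

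To prove surjectivity in degree $m\ge1$ we use an argument of Grauert~\cite{Gra}. Let $V_m\subset Y$ be defined by $\cJ^m$. The obstructions to building a retraction $V_m\to V$ order by order lie in $H^1(T_V\otimes\cJ^j/\cJ^{j+1})=0$. Also $\mathrm{Pic}(V_m)\to\mathrm{Pic}(V)$ is injective, because $H^1(\cJ^j/\cJ^{j+1})=0$ for $j\ge1$. Thus every line bundle on $V_m$ is pulled back from $V$, and its sections on $V$ extend to $V_m$. By~\eqref{eq:thick}, a section of $\OO_V(-mD)(d)$ lifts to $(\cP^m/\cF^m)(d)\subset(\OO/\cF^m)(d)$. As $R/\ff^m$ has depth at least two, this lift comes from a form of degree $d$, which necessarily lies in $P^{(m)}$.

Now let $g\in P^{(m)}$ be a form in the kernel, so that $g$ is a section of a twist of $\cF^j\cP^{m-j}$ with $j=1$. If $j<m$, then~\eqref{eq:graded} and surjectivity allow us to increase $j$ by subtracting an element of $\ff^jP^{(m-j)}$. When $j=m$ we have $g\in\ff^m$. So the kernel is $\ff P^{(m-1)}$.

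Finally, for $m\ge2$ we see that $P^{(m)}=\sum_{0<i<m}P^{(i)}P^{(m-i)}$ if and only if $B_m=\sum_{0<i<m}B_iB_{m-i}$. Each $B_m$ is a finite $R$-module, so the last assertion follows.
\end{proof}

For divisors $L$ and $H$ on a projective variety $W$ we write
\[
\cR(W;L,H)=\bigoplus_{a,b\ge0}H^0(W,aL+bH).
\]

\begin{corollary}\label{cor:Link}
Suppose $W$ is a smooth projective variety of dimension $n$, $L$ is a divisor, $H$ is an ample divisor, and $N\ge2n+3$. One can compute a homogeneous prime $P\subset K[x_0,\ldots,x_N]$ such that $R_s(P)$ is Noetherian if and only if $\cR(W;L,H)$ is finitely generated.
\end{corollary}

\begin{proof}
On $W'=W\times\PP^1$ let $L'$ be the pullback of $L$ and let $H'=H\boxtimes\OO(1)$. The ring
\[
S=\bigoplus_{m\ge0,\,d\in\Z}H^0(W',mL'+dH')=\bigoplus_{m,d\ge0}H^0(W,mL+dH)\otimes K[z_0,z_1]_d
\]
is a Segre product which surjects onto $\cR(W;L,H)$, so one of these rings is finitely generated if and only if the other is. Choose $e$ so that $A=L'+eH'-K_{W'}$ is very ample, and let $V$ be a general quadric section of the projective cone over $W'$ in the embedding given by $A$. Then $V$ is a smooth variety, projection from the vertex is a double cover $\phi:V\to W'$, and $K_V=\phi^*(L'+eH')$. Embed $V$ in $\PP^N$ by general sections of a very ample multiple of $\phi^*H'$.

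The domain $\bigoplus_{m\ge0,\,d\in\Z}H^0(V,\phi^*(mL'+dH'))$ is integral over both $S$ and $B(V)$, and both extensions of fraction fields are finite. Finite generation passes up and down such extensions, by finiteness of integral closure and the Artin--Tate lemma. Now apply Theorem~\ref{thm:Link}.
\end{proof}

\section{Diophantine equations and convex cones}\label{sec:Cones}

We begin by encoding an equation in a matrix group.

\begin{proposition}\label{prop:Group}
From $\Phi\in\Z[y_1,\ldots,y_k]$ one can compute a lattice $\Lambda$, a vector $v\in\Lambda$, and generators $g_1,\ldots,g_r$ of a group $G\subset GL(\Lambda)$ with the following properties.
\begin{enumerate}
\item[(a)] Every nonzero element of the dual lattice $\Lambda^*$ has infinite $G$-orbit.
\item[(b)] If $\Phi$ has an integer zero, then finitely many elements of $Gv$ generate $\Lambda_\RR$ as a convex cone.
\item[(c)] If $\Phi$ has no integer zero, then some nonzero $\xi\in\Lambda^*$ is non-negative on $Gv$.
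\end{enumerate}
Moreover $r$ and the rank of $\Lambda$ are bounded in terms of $k$ and $\deg\Phi$.
\end{proposition}

\begin{proof}
Replacing $\Phi$ by $\Phi^2+(y_{k+1}-1)^2$ and $k$ by $k+1$, we may assume $\Phi(0)\ne0$. Put
\[
F(y)=1-2(y_1^2+\cdots+y_k^2)\,\Phi(y)^2\,\Phi(-y)^2.
\]
This is a nonconstant even polynomial. For $y\in\Z^k$ we have $F(y)=1$ if $y=0$ or $\Phi(y)\Phi(-y)=0$, and $F(y)\le-1$ otherwise. Let $\Lambda$ be the group of polynomials spanned by the translates $\alpha_y(z)=F(z-y)$, $y\in\Z^k$. By Newton interpolation those with $y\in\{0,\ldots,\deg F\}^k$ suffice. The rule $\langle\phi,\alpha_y\rangle=\phi(y)$ defines a nondegenerate symmetric form on $\Lambda$. Let $s_y(\phi)=\phi-2\phi(y)\alpha_y$ be the reflection in $\alpha_y$. We let $G$ be generated by $s_0$, the substitution $z\mapsto-z$, and the $k$ unit translations. This group preserves the form and contains every $s_y$. Put $v=\alpha_0+\alpha_{y'}\neq0$, where $F(y')\le-1$.

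(a) Use the form to identify $\Lambda^*_\RR$ with $\Lambda_\RR$. A polynomial with finitely many translates is constant. If $\phi$ has finite orbit, then both $\phi$ and $s_0\phi=\phi-2\phi(0)F$ are constant, so $\phi=0$.

(b) A nonzero invariant subspace of $\Lambda_\RR$ contains some $\alpha_y$, hence all of them. So $G$ acts irreducibly. Suppose $\Phi(y)=0$ and put $\delta=\alpha_0-\alpha_y$. Then $\delta\ne0$, since otherwise every factor of $1-F$, including the sum of squares, would be constant in the direction $y\neq0$. As $\langle\alpha_0,\alpha_y\rangle=1$, the element $g=s_0s_y$ satisfies
\[
(g-1)\phi=-2\langle\phi,\delta\rangle\alpha_0+2\langle\phi,\alpha_y\rangle\delta,\qquad(g-1)\alpha_0=2\delta,\qquad(g-1)\delta=0.
\]
Thus $g^m\phi/m^2\to-2\langle\phi,\delta\rangle\delta$. Since $Gv$ spans $\Lambda_\RR$, the closed convex cone $C$ which it generates contains $\delta$ or $-\delta$. The substitution $z\mapsto y-z$ negates $\delta$, so $C$ contains both. By irreducibility $C\cap-C=\Lambda_\RR$. A dense convex cone is the whole space, and (b) follows.

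(c) Now $F(y)\le-1$ for all $y\ne0$. An element of $Gv$ has the form $s_{z_m}\cdots s_{z_1}\phi_0$, where $z_i\ne z_{i+1}$ and $\phi_0=\alpha_a+\alpha_b$ with $a\ne b$. Note that $\phi_0\le0$ on $\Z^k$. Write $\phi_i=s_{z_i}\phi_{i-1}=\phi_{i-1}+2c_i\alpha_{z_i}$, where $c_i=-\phi_{i-1}(z_i)$, and put $c_0=0$. We claim that
\[
c_i\ge c_{i-1},\qquad\phi_i(z_i)=c_i,\qquad\phi_i(z)\le-c_i\ \text{ for }z\ne z_i.
\]
Indeed, induction gives $c_i\ge c_{i-1}\ge0$ and $\phi_{i-1}\le c_{i-1}$ on $\Z^k$, so that $\phi_i(z)\le c_{i-1}-2c_i\le-c_i$ for $z\neq z_i$. Thus $\phi_m$ is a non-negative combination of the $\alpha_z$. Since $\langle v,\alpha_z\rangle=v(z)\le0$, we may take $\xi=-\langle v,\cdot\rangle$.
\end{proof}

\subsection{A graph with monodromy $G$}

Choose $v_1,\ldots,v_s$ generating $\Lambda$ as a monoid, with $s=\max\{4,2\operatorname{rank}\Lambda\}$, and extend this sequence periodically. Put $n=s(r+2)$. For $k=1,\ldots,r$ form the following list of $3n$ \textit{indices}, with integers read modulo $n$, and give each entry the \textit{label} shown beneath it.
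\[
\begin{array}{ccc|ccc|ccc}
ks+1&\cdots&ks+n&(k,1)&\cdots&(k,n)&ks+1&\cdots&ks+n\\
v_1&\cdots&v_n&v_1&\cdots&v_n&g_kv_1&\cdots&g_kv_n
\end{array}
\]
The runs of $n$ consecutive entries are the vertices of a path of length $2n$. Identifying the ends of all $r$ paths to one vertex $o$ gives a bouquet $\cG$ of $r$ cycles. Write $\sigma_q$ for the set of $n$ indices at a vertex $q$, so $\sigma_o=\Z/n$. For an edge $e$ from $q$ to $q'$ put $\tau_e=\sigma_q\cap\sigma_{q'}$. We always write $\sigma_q=\tau_e\cup\{i\}$ and $\sigma_{q'}=\tau_e\cup\{i'\}$. These sets have three properties.
\begin{enumerate}
\item[(G1)] Distinct edges at $q$ omit distinct elements of $\sigma_q$.
\item[(G2)] For each index $j$, the edges with $j\in\tau_e$ form a tree of diameter less than $2n$.
\item[(G3)] Distinct edges satisfy $|\tau_e\cap\tau_{e'}|\le n-2$, with equality exactly when they share a vertex.
\end{enumerate}
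Only (G3) for edges on different cycles needs comment. The only sets $\tau_e$ on the $k$th cycle with at least $n-2$ elements of $\sigma_o$ omit $\{ks+1\}$, $\{ks+1,ks+2\}$, $\{ks\}$, or $\{ks-1,ks\}$, and these are disjoint for different $k$.

Each $\tau_e$ contains $s$ consecutive entries from one block of its list, so its labels $\lambda_j$ generate $\Lambda$ as a monoid. We can therefore choose integers $w_{ej}\ge1$ and $c^0_{ej}$, for $j\in\tau_e$, with
\[
\sum_jw_{ej}\lambda_j=0,\qquad\sum_jc^0_{ej}\lambda_j=\lambda_i+\lambda_{i'}.
\]
Put $c_{ej}=c^0_{ej}+\beta w_{ej}$, where $\beta$ is a large integer specified below.

Let $\cT$ be the universal covering tree of $\cG$, with deck group $\Gamma$. Vertices over $o$ are called \textit{hubs}. Fix a hub $\tilde o$ and let $\cD$ be the union of the lifts of the $r$ cycles starting at $\tilde o$. The $k$th lift ends at $\gamma_k\tilde o$, and the $\gamma_k$ freely generate $\Gamma$. Let $M$ be the group of families $u=(u^q)$, with $u^q\in\Z^{\sigma_q}$ for each vertex $q$ of $\cT$, such that along every edge the coordinates in $\tau_e$ agree and
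\begin{equation}\label{eq:transport}
u_i+u_{i'}=\sum_{j\in\tau_e}c_{ej}u_j.
\end{equation}
Each map $u\mapsto u^q$ identifies $M$ with $\Z^n$, and $\Gamma$ acts on $M$. Extend the labels from $\cD$ to $\cT$ equivariantly, using $\gamma_k\mapsto g_k$. Evaluating a linear form on the labels gives an equivariant inclusion $\Lambda^*\subset M$. For $u\in M_\RR$ put
\[
|u|_q=\max_j|u^q_j|,\qquad\|u\|_q=\min_{\xi\in\Lambda^*_\RR}|u-\xi|_q,\qquad w_e(u)=\sum_{j\in\tau_e}w_{ej}u_j.
\]
Note that $w_e$ vanishes on $\Lambda^*_\RR$.

Let $\lambda:\RR^{\sigma_o}\to\Lambda_\RR$ be given by the labels at $\tilde o$. For distinct edges $e,e'$ at $o$, the vector $w_e+w_{e'}\in\ker\lambda$ has positive entries by (G1). Choose a finite set $\cY_0\subset\ker\lambda$ of primitive integer vectors with positive entries, such that the cone they generate contains a neighborhood in $\ker\lambda$ of every $w_e+w_{e'}$. At a hub $q$, the quantity $\|u\|_q$ is a norm of the restriction of $u^q$ to $\ker\lambda$. So there is a rational $\epsilon\in(0,1/4]$, independent of $\beta$, such that for distinct edges $e,e'$ at a hub $q$
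\begin{equation}\label{eq:two}
u^q\cdot y\ge0\text{ for all }y\in\cY_0\quad\Longrightarrow\quad w_e(u)+w_{e'}(u)\ge2\epsilon\|u\|_q.
\end{equation}
Choose also a primitive integer vector $y_*$ with positive entries such that $\lambda(y_*)$ is a positive multiple of $v$, and put $\cY=\cY_0\cup\{y_*\}$.

Let $\kappa$ be an upper bound for all the sums $\sum_jw_{ej}$ and $1+\sum_j|c^0_{ej}|$. We take any $\beta\ge2\kappa^2/\epsilon$ for which all $c_{ej}\ge3$. We call an edge $e$ of $\cT$, oriented away from $q$, \textit{expanding} for $u$ if $w_e(u)\ge\epsilon\|u\|_q$.

\begin{lemma}\label{lem:Expand}
Let $e_0,e_1,\ldots$ be a path in $\cT$ without backtracking, with vertices $q_0,q_1,\ldots$. Suppose $e_0$ is expanding for $u$ and $|u|_{q_0}\le\eta\,w_{e_0}(u)$ with $\eta>0$. There is an integer $m_0$, depending on $\eta$ but not on $u$ or the path, such that every coordinate of $u^{q_m}$ is at least $2^{m-m_0}|u|_{q_0}$ for $m\ge m_0$.
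\end{lemma}

\begin{proof}
Write $w_m=w_{e_m}(u)$. By~\eqref{eq:transport}, the coordinate introduced by $e_m$ differs from $\beta w_m$ by at most $\kappa|u|_{q_m}$. Its index belongs to $\tau_{e_{m+1}}$ by (G1). So if $w_m\ge0$, then
\[
w_{m+1}\ge\beta w_m-\kappa^2|u|_{q_m},\qquad|u|_{q_{m+1}}\le\beta w_m+\kappa|u|_{q_m}.
\]
Applying these to $u-\xi$ shows that they also hold with $\|\cdot\|$ in place of $|\cdot|$. If $e_m$ is expanding we get $w_{m+1}\ge\beta w_m/2$ and $\|u\|_{q_{m+1}}\le2\beta w_m\le4w_{m+1}$. Hence every $e_m$ is expanding, and $w_m\ge2^mw_0$.

Since $\beta\ge8\kappa$, a bound $|u|_{q_m}\le\eta_mw_m$ gives $|u|_{q_{m+1}}\le(2+\eta_m/4)w_{m+1}$. So $|u|_{q_m}\le3w_m$ after a number of steps depending only on $\eta$. From then on the coordinate introduced by $e_m$ is at least $(\beta-3\kappa)w_m\ge2^m|u|_{q_0}/\eta$. By (G2), every coordinate at a vertex $q_m$ with $m\ge 2n$ was introduced within the previous $2n$ steps, and the lemma follows.
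\end{proof}

\subsection{The cone}

For each vertex $q$ of $\cG$ let $\cY_q$ be a finite set of nonzero vectors in $\Z_{\ge0}^{\sigma_q}$ which contains the unit vectors, with $\cY\subset\cY_o$. Give each $y\in\cY_q$ a positive integer $h_y$. These data are arbitrary for now and will be chosen in Section~\ref{sec:Sections}. Put $\ell_y=0$ if $y\in\cY$ and $\ell_y=1$ otherwise. Define the $\Gamma$-invariant cone
\[
\Omega=\{(u,a,b)\in M_\RR\times\RR^2_{\ge0}\mid u^q\cdot y\ge bh_y-a\ell_y\text{ for all }q\in\cT,\ y\in\cY_q\},
\]
and write $\Omega_\Z$ for its lattice points. We call $u\in M$ \textit{proper} if $\min_ju^q_j\to\infty$ as $q\to\infty$ in $\cT$.

\begin{proposition}\label{prop:Zero}
Suppose $\Phi$ has an integer zero. Then there is a rational polyhedral cone $\Pi\subset\Omega$ such that for each $(u,a,b)\in\Omega_\Z$ there is a lattice point $(u',a,b)\in\Pi$ with $u^q\ge(u')^q$ coordinatewise for all $q\in\cD$. Moreover $u$ is zero or proper.
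\end{proposition}

\begin{proof}
By Proposition~\ref{prop:Group}(b) there is a $d_0$ such that no nonzero $\xi\in\Lambda^*_\RR$ is non-negative on $y_*$ at all hubs within distance $d_0$ of $\tilde o$. By compactness and $\Gamma$-invariance there is an $\eta>0$ with the following property: if $u$ is non-negative on $\cY$ at all hubs within distance $d_0$ of a hub $q$, then $|u|_q\le\eta\epsilon\|u\|_q$. In that case Lemma~\ref{lem:Expand} applies, with one fixed $m_0$, to every expanding edge at $q$. By~\eqref{eq:two}, at most one edge at $q$ fails to be expanding.

Let $d$ be a large multiple of $2n$, so that the vertices at distance $d$ from $\tilde o$ are hubs. Let $\Pi$ be the set of $(u,a,b)\in\Omega$ for which all edges leading from these hubs away from $\tilde o$ are expanding. This imposes finitely many rational linear inequalities, since $\|\cdot\|_q$ is a maximum of finitely many rational linear forms. Suppose $(u,a,b)\in M_\RR\times\RR_{\ge0}^2$ satisfies them, together with the inequalities of $\Omega$ within distance $d+d_1$ of $\tilde o$, where $d_1\ge d_0,m_0$. At a hub $q$ at distance $d$ we have $b\le u^q\cdot y_*$, so $b$ is at most a constant times $|u|_q$. If $d_1$ is large, Lemma~\ref{lem:Expand} shows that all coordinates of $u$ more than $d_1$ steps beyond $q$ are at least $b\max_yh_y$. So the remaining inequalities of $\Omega$ hold automatically, and $\Pi$ is rational polyhedral.

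Suppose $(u,a,b)\in\Omega_\Z\setminus\Pi$. Then $u\ne0$, and some hub $\gamma^{-1}\tilde o$ at distance $d$ has an outward edge which is not expanding. Its edge toward $\tilde o$ is therefore expanding. For $q\in\cD$, Lemma~\ref{lem:Expand} gives
\[
\min_ju^q_j\ge2^{d-2n-m_0}|\gamma u|_{\tilde o}\ge2|\gamma u|_q,
\]
where the last inequality holds for all $u$ if $d$ was chosen large enough. Thus $u\ge\gamma u$ on $\cD$ and $|\gamma u|_{\tilde o}\le|u|_{\tilde o}/2$. These norms are positive integers, so by repeating this step we reach a translate $u'$ of $u$ with $(u',a,b)\in\Pi$. If $u'\ne0$, it is proper by Lemma~\ref{lem:Expand}, and hence so is $u$.
\end{proof}

\begin{proposition}\label{prop:NoZero}
Put $z=\sum_{y\in\cY_0}y$.
\begin{enumerate}
\item[(a)] If $(u,a,0)\in\Omega_\Z$ and $u\ne0$, then $u^{\tilde o}\cdot z\ge1$.
\item[(b)] Suppose $\Phi$ has no integer zero, and let $\xi$ be as in Proposition~\ref{prop:Group}(c). Let $u_+\in M$ have all coordinates $1$ at $\tilde o$. For each integer $m\ge0$, the element $u_++m\xi$ is proper and $(u_++m\xi,a,0)\in\Omega_\Z$ for $a\gg0$.
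\end{enumerate}
\end{proposition}

\begin{proof}
(a) Otherwise $u^{\tilde o}$ vanishes on $\cY_0$, hence on $\ker\lambda$, so $u\in\Lambda^*$. The inequalities for unit vectors at the hubs give $u(gv_j)\ge-a$ for all $g\in G$ and all $j$. Since the $v_j$ generate $\Lambda$ as a monoid, the orbit of $u$ is bounded and so finite. This contradicts Proposition~\ref{prop:Group}(a).

(b) Every edge $e$ at $\tilde o$ satisfies $w_e(u_++m\xi)\ge1\ge\|u_++m\xi\|_{\tilde o}$, so properness follows from Lemma~\ref{lem:Expand}. Hence the inequalities with $\ell_y=1$ hold for $a\gg0$. Since all $c_{ej}\ge3$, induction along a path leaving $\tilde o$ shows that each new coordinate of $u_+$ is at least as large as all earlier ones. So $u_+$ is positive everywhere. At every hub $\xi$ vanishes on $\cY_0$ and is non-negative on $y_*$. Thus the inequalities with $\ell_y=0$ hold too.
\end{proof}

\section{Section rings of blowups of projective space}\label{sec:Sections}

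We now build a variety on which the lattice points of $\Omega$ are the exponents of sections of line bundles.

\begin{lemma}\label{lem:Contract}
For $\beta\gg0$ one can compute a smooth projective variety $X$ of dimension $n$, with divisors $\Delta_j$, points $p_q$, and curves $C_e\cong\PP^1$ corresponding to the indices, vertices, and edges of $\cG$, such that the following hold.
\begin{enumerate}
\item[(a)] The curve $C_e$ joins the points $p_q,p_{q'}$ given by the ends of $e$, and two curves meet only at the point given by a common vertex.
\item[(b)] In a neighborhood of $C_e$, this curve is the transversal intersection of the $\Delta_j$ with $j\in\tau_e$, and $\Delta_j\cdot C_e=-c_{ej}$. The divisors $\Delta_i$ and $\Delta_{i'}$ meet $C_e$ transversally, at $p_q$ and $p_{q'}$ only, and the other divisors miss $C_e$.
\item[(c)] There is a morphism $\pi:X\to\overline X$ to a normal projective variety which contracts $Z=\bigcup C_e$ to a point $x$ and restricts to an isomorphism $X\setminus Z\cong\overline X\setminus\{x\}$.
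\end{enumerate}
\end{lemma}

\begin{proof}
Begin with hyperplanes $\Delta_j$ in general position in $\PP^n$, the points $p_q=\bigcap_{j\in\sigma_q}\Delta_j$, and the lines $C_e=\bigcap_{j\in\tau_e}\Delta_j$. Then (a) follows from (G3). Call a point of $C_e$ \textit{extra} if it lies on some $\Delta_j$ with $j\notin\sigma_q\cup\sigma_{q'}$. Let $S$ be a union of $d$ hyperplanes: a general one through each extra point, and further general ones, enough that the ideal of $Z$ is generated in degrees less than $d$. Then $S$ avoids the $p_q$ and meets each $C_e$ in $d$ distinct points. Nothing so far depends on $\beta$, so we may assume that all $c_{ej}\ge d-1$.

At each point of $S\cap C_e$ take affine coordinates $x_0$ and $x_j$, $j\in\tau_e$, which define $S$ and the $\Delta_j$. Perform the weighted blowup with weights $1$ and $\omega_j$. We take all $\omega_j=1$, except at one point of each line, not an extra point, where we take $\omega_j=c_{ej}-d+2$. Let $X_0$ be the result, and keep the same names for strict transforms. The new points of $X_0\setminus S$ lie in the smooth charts with coordinates $x_0$ and $x_j/x_0^{\omega_j}$. These charts show that $Z\cap S=\emptyset$ and that (b) holds, since
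\[
\Delta_j\cdot C_e=1-(d-1)-(c_{ej}-d+2)=-c_{ej}.
\]

Let $\mathsf h$ be the pullback of a hyperplane and $E$ the sum of the exceptional divisors. Then $S\sim d\mathsf h-E$ is $\Q$-Cartier and ample over $\PP^n$. Let $C$ be an irreducible curve which is neither exceptional nor contained in $Z$. Some form of degree $d-1$ vanishes on $Z$ but not on $C$, so $(S-\mathsf h)\cdot C\ge0$. Thus $S\cdot C>0$ for every irreducible curve $C\not\subset Z$. Also $(S-\mathsf h)|_S$ is nef and $S+m\mathsf h$ is ample for $m\gg0$, so $S|_S$ is ample. An effective Cartier divisor with ample normal bundle has a base point free multiple~\cite[Theorem~III.4.2]{Har}. Applying this to a multiple of $S$ and taking the Stein factorization gives a morphism $X_0\to\overline X_0$ as in (c).

The singularities of $X_0$ are simplicial toric and lie on $S$. Resolve them torically~\cite[Theorem~11.1.9]{CLS}. This is the blowup of an ideal cosupported away from $Z$, and we blow up the same ideal on $\overline X_0$ to obtain $\pi:X\to\overline X$.
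\end{proof}

Let $\widehat X_e$ be the formal completion of $X$ along $C_e$. The conormal bundle of $C_e$ is $\bigoplus\OO(c_{ej})$, whose symmetric powers have no $H^1$. So a line bundle of degree zero on $\widehat X_e$ is trivial. In particular there are meromorphic functions $z_i$ and $z_j$, $j\in\tau_e$, with divisors $\Delta_i-\Delta_{i'}$ and $\Delta_j+c_{ej}\Delta_{i'}$. They identify $\widehat X_e$ with the completion of the total space of $\bigoplus\OO(-c_{ej})$ along its zero section. We call $(z_i,z_j)$ and $(z_i^{-1},z_jz_i^{c_{ej}})$ \textit{toric coordinates} for $e$ at $p_q$ and $p_{q'}$. The exponents of a monomial at the two ends are related by~\eqref{eq:transport}. The next lemma says that these coordinates can be matched up at the vertices.

\begin{lemma}\label{lem:Coordinates}
There are formal coordinates $(x_{qj})_{j\in\sigma_q}$ at each $p_q$, and toric coordinates for each edge, such that the toric coordinates at $p_q$ of every edge at $q$ are scalar multiples of the $x_{qj}$.
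\end{lemma}

\begin{proof}
Start with any toric coordinates $z_{eqj}$ and any local equations $x_{qj}$ of the $\Delta_j$. Then $z_{eqj}$ is a scalar multiple of $x_{qj}(1+\psi_{eqj})$, where $\psi_{eqj}$ vanishes at $p_q$. Suppose all $\psi_{eqj}$ have order at least $m\ge1$. We remove their terms of degree $m$.

Fix $q$, $j$, and a monomial $x_q^u$ of degree $m$. Call an edge $e$ at $q$ good if the index $i$ which it omits has $u_i\le m/2$. By (G1), at most one edge is not good. Multiplying $x_{qj}$ by $1+\alpha x_q^u$ for a suitable scalar $\alpha$ removes $x_q^u$ from $\psi_{eqj}$ for that edge. For a good edge, \eqref{eq:transport} gives $u_{i'}\ge3(m-u_i)-u_i>u_i$. So the monomial $z_{eq}^u$ is regular on $\widehat X_e$, vanishes on $C_e$, and has degree greater than $m$ at the other end. Multiply $z_{eqj}$ by a suitable unit $1+\alpha_ez_{eq}^u$, and change the toric coordinates at the other end accordingly. This removes $x_q^u$ from $\psi_{eqj}$. No other term of degree at most $m$ in any $\psi$ is affected.

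Do this for all $q,j,u$, and then increase $m$. The process converges, since only finitely many regular monomials on $\widehat X_e$ have a given order along $C_e$.
\end{proof}

Let $u\in M$. For each edge $e$ of $\cT$, with image $\bar e$ in $\cG$, let $\chi^u_e$ be a monomial on $\widehat X_{\bar e}$ whose exponents at the two ends $q,q'$ are $u^q$ and $u^{q'}$. Since $\cT$ is a tree, Lemma~\ref{lem:Coordinates} allows us to scale these monomials so that adjacent edges give the same element at their common vertex, and so that the coefficient at $\tilde o$ is $1$.

We now define the line bundles. Subdivide the orthant $\RR_{\ge0}^{\sigma_o}$ by star subdivisions at the vectors of $\cY$, and resolve without changing its proper faces. This gives a projective toric modification $\mu:W\to X$ centered at $p_o$, with $W$ smooth. Let $\cY_o$ be the set of primitive ray generators of the fan, and let $\cY_q$ be the set of unit vectors for $q\ne o$. Write $D_y$ for the divisor on $W$ given by $y$, so the unit vectors give the strict transforms of the $\Delta_j$. By Lemma~\ref{lem:Contract}(b), $-\sum\Delta_j$ is ample over $\overline X$. Subtracting a suitable effective $\mu$-exceptional divisor from a large multiple of its pullback, we find positive integers $h_y$ such that $H_0=-\sum h_yD_y$ is ample over $\overline X$. Here each divisor is counted once. These choices fix the cone $\Omega$. Put $L_0=\sum\ell_yD_y$.

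Choose a very ample divisor $A$ on $\overline X$ avoiding $x$, and denote its pullback by $A$ as well. We take $A$ so positive that $H_0+A$ is ample and that $L_0+A$ and $H_0+A$ are generated by global sections away from the fiber over $x$. Put
\[
L=L_0+2A,\qquad H=H_0+2A,\qquad\cR=\bigoplus\cR_{a,b}=\cR(W;L,H).
\]
We view $\cR_{a,b}$ as a space of rational functions on $X$. By a \textit{formal section} of degree $(a,b)$ we mean a section of the completion of $\mu_*\OO_W(aL+bH)$ along $Z$.

\begin{lemma}\label{lem:Formal}
\begin{enumerate}
\item[(a)] For each edge $e$ of $\cT$, a formal section of degree $(a,b)$ restricts on $\widehat X_{\bar e}$ to a series in the monomials $\chi_e^u$ with $(u,a,b)\in\Omega_\Z$.
\item[(b)] Suppose $(u,a,b)\in\Omega_\Z$ and $u$ is proper. For each $k\ge1$ there is a formal section $\theta_k(u)$ of degree $(ka,kb)$ which restricts on each $\widehat X_{\bar e}$ to the $k$th elementary symmetric function of the $\chi_e^u$, as $e$ runs over the lifts of $\bar e$.
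\item[(c)] For $a+b\gg0$, the formal sections of degree $(a,b)$ are generated over $\widehat\OO_{\overline X,x}$ by $\cR_{a,b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Mayer--Vietoris sequence for completions along closed subsets, a formal section is a collection of sections on the $\widehat X_{\bar e}$ which agree in the completed stalks at the $p_q$. The stalk at $p_q$ consists of the Laurent series whose exponents $u^q$ satisfy $u^q\cdot y\ge bh_y-a\ell_y$ for all $y\in\cY_q$. Along an edge, \eqref{eq:transport} carries the exponents which occur at one end to those which occur at the other. So an exponent which occurs satisfies these inequalities at every vertex of $\cT$. This proves (a). The series in (b) converge because $u$ is proper, and they agree at the $p_q$ by our scaling of the $\chi_e^u$.

For (c), let $\mathcal A=\bigoplus\mathcal A_{a,b}$ be the $\OO_{\overline X}$-algebra generated by the global sections of $L_0+A$ and $H_0+A$. It is a coherent sheaf on the product of $\overline X$ with an affine space. Serre vanishing gives an $m_1$ such that $H^i(\mathcal A_{a,b}(mA))=0$ for all $i>0$, $m\ge m_1$, and all $a,b$. Put $\mathcal M=(\pi\mu)_*\OO_W(aL+bH)$. The inclusion $\mathcal A_{a,b}((a+b)A)\subset\mathcal M$ has cokernel supported at $x$. So for $a+b\ge m_1+n$ the sheaf $\mathcal M$ is $0$-regular, hence globally generated. Now (c) follows from the theorem on formal functions.
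\end{proof}

\begin{theorem}\label{thm:Sections}
The ring $\cR(W;L,H)$ is finitely generated if and only if $\Phi$ has an integer zero.
\end{theorem}

\begin{proof}
Suppose first that $\Phi$ has no integer zero but that $\cR$ is finitely generated. Then so is its quotient $\bigoplus_a\cR_{a,0}$. Expand homogeneous generators of this quotient at $p_o$. By Lemma~\ref{lem:Formal}(a) and Proposition~\ref{prop:NoZero}(a), every nonzero exponent $u$ which occurs has $u\cdot z\ge1$, and the coordinates of these exponents are bounded below. Since $z$ has positive entries, the ratios $\max_j|u_j|/(u\cdot z)$ are bounded. So there is a neighborhood $U$ of $z$ in the open orthant such that $u\cdot z'\ge0$ for all these $u$ and all $z'\in U$. The same is then true of the exponents of every element of every $\cR_{a,0}$. By Lemma~\ref{lem:Formal}(c) it is true for every formal section of degree $(a,0)$ with $a\gg0$.

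A proper element of $M$ has trivial stabilizer in the free group $\Gamma$, so there is no cancellation in $\theta_1(u_++m\xi)$. Proposition~\ref{prop:NoZero}(b) now gives $(u_++m\xi)^{\tilde o}\cdot z'\ge0$ for all $m\ge0$ and $z'\in U$. Hence $\xi^{\tilde o}$ is non-negative on $U$. But it is a nonzero linear form which vanishes at $z$, a contradiction.

Now suppose that $\Phi$ has an integer zero. Regard $\cR$ as a subring of $K(X)[T_1,T_2]$, and let $\cR'$ be the subalgebra generated by the $\cR_{a,b}$ with $a+b\le m$. We claim that for some $m$ the ring $\cR$ is integral over $\OO_{X,p}[\cR']$ for every closed point $p\in X$. This suffices. Indeed, the normalization of $\OO_X[\cR']$ is a coherent sheaf on $X\times\operatorname{Spec}\cR'$, so its global sections form a finite $\cR'$-module, and by the claim they contain $\cR$.

The claim is clear if $p\notin Z$, where $L$ and $H$ are generated by global sections. So let $p\in C_{\bar e}$ with $e$ an edge of $\cD$. By faithful flatness we may replace $\OO_{X,p}$ by its completion $\widehat\OO$. Take a finite set of generators $(u,a,b)$ for the monoid of lattice points of the cone $\Pi$ in Proposition~\ref{prop:Zero}. By that proposition and Lemma~\ref{lem:Formal}(a), $\cR$ lies in the $\widehat\OO$-algebra generated by the corresponding elements $\chi_e^uT_1^aT_2^b$. Here we use that the graded pieces of this algebra are finite $\widehat\OO$-modules, hence closed under convergent sums. It remains to show that each of these elements is integral over $\widehat\OO[\cR']$, for an $m$ independent of $p$.

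If $a=b=0$, then $\chi^u_e\in\widehat\OO$. Otherwise we replace $(u,a,b)$ by a multiple so that Lemma~\ref{lem:Formal}(c) applies. If $u=0$, then $\chi_e^u=1$ is a formal section and we are done. If not, then $u$ is proper. List the monomials given by the lifts of $\bar e$ as $\phi_1=\chi^u_e,\phi_2,\ldots$. There is a $k_0$ such that $\phi_l/\phi_1$ is regular and vanishes along $C_{\bar e}$ for all $l>k_0$. Let $\nu$ be a discrete valuation centered at the maximal ideal of $\widehat\OO$. The minimum of the $\nu(\phi_l)$ is attained exactly $k$ times for some $k\le k_0$. Then $\theta_k(u)$ has a unique term of least value, so
\[
\nu(\theta_k(u))=k\min_l\nu(\phi_l)\le k\,\nu(\phi_1).
\]
By the valuative criterion for integral closure~\cite[Theorem~6.8.3]{HS}, $\phi_1^{k_0!}$ is integral over the fractional ideal generated by the $\theta_k(u)^{k_0!/k}$ with $k\le k_0$. Since $\theta_k(u)\in\widehat\OO\cdot\cR_{ka,kb}$ by Lemma~\ref{lem:Formal}(c), any $m\ge k_0(a+b)$ will do. There are finitely many edges $e$ and generators $(u,a,b)$, so the claim follows.
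\end{proof}

\section{The Noetherian property of the symbolic Rees algebra is undecidable}\label{sec:Main}

We can now prove our main result.

\begin{theorem}\label{thm:Main}
There are an integer $N$ and an algorithm which assigns to every Turing machine generators of a homogeneous prime ideal $P\subset K[x_0,\ldots,x_N]$ such that $R_s(P)$ is Noetherian if and only if the machine halts. In particular, no algorithm decides whether a homogeneous prime of this ring has Noetherian symbolic Rees algebra.
\end{theorem}

\begin{proof}
By the theorem of Davis, Putnam, Robinson, and Matiyasevich~\cite{Mat}, there is an integer polynomial $U(e,y_1,\ldots,y_k)$ such that the machine with number $e$ halts if and only if $\Phi=U(e,\cdot)$ has an integer zero. From $\Phi$ we compute $W$, $L$, and $H$ as in Sections~\ref{sec:Cones} and~\ref{sec:Sections}. The choices in Section~\ref{sec:Cones} require only linear algebra and linear programming. Those in Section~\ref{sec:Sections} require blowups, a Stein factorization, and searches for base point free or very ample divisors. The cone $\Pi$ and the formal coordinates appear only in the proofs and are never computed.

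The degree of $\Phi$ and its number of variables are bounded independently of $e$, and hence so is $n=\dim W$. Choose $N\ge2n+3$ for all $e$, and apply Theorem~\ref{thm:Sections} and Corollary~\ref{cor:Link}.
\end{proof}

We turn to what can be computed, and recall two results of~\cite{DD}. If $R_s(I)$ is generated in degrees at most $d$ and $\nu_1,\nu_2,\ldots$ are the finitely many Rees valuations of $I$, then~\cite[Corollary~3.6]{DD} gives
\begin{equation}\label{eq:DD}
\wrho(I)=\max_{i,\ 1\le j\le d}\frac{j\,\nu_i(I)}{\nu_i(I^{(j)})}.
\end{equation}
Given $\wrho(I)$ and one pair with $I^{(s)}\not\subset I^r$ and $s/r>\wrho(I)$, \cite[Proposition~2.2]{DD} gives an explicit finite range of pairs in which the supremum defining $\rho(I)$ is attained.

\begin{theorem}\label{thm:Algorithm}
There is an algorithm which, given a nonzero proper ideal $I\subset R$, stops if and only if $R_s(I)$ is Noetherian. When it stops it returns generators of $R_s(I)$ and the exact values of $\wrho(I)$ and $\rho(I)$.
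\end{theorem}

\begin{proof}
For a fixed $d$ let $\bigoplus I_mt^m$ be the subalgebra of $R_s(I)$ generated in degrees at most $d$. The $I_m$ decrease, and $I^m\subset I_m\subset I^{(m)}$. So $I_m=I^{(m)}$ for all $m$ if and only if every nonzerodivisor on $R/I$ is a nonzerodivisor on $\bigoplus I_m/I_{m+1}$. This algebra is finitely generated, and the condition can be read off from its associated primes. Run this test for $d=1,2,\ldots$. It eventually succeeds if and only if $R_s(I)$ is Noetherian. We then compute $\wrho=\wrho(I)$ by~\eqref{eq:DD}, obtaining the Rees valuations from the normalized blowup of $I$.

Let $a_1t^{s_1},\ldots,a_lt^{s_l}$ generate $R_s(I)$ over $R$. Compute a Hilbert basis of the monoid of all $(\alpha,r)\in\Z_{\ge0}^{l+1}$ with $\sum\alpha_is_i\ge\wrho\,r$. Let $\mathcal H\subset R[t]$ be the corresponding set of elements $a^\alpha t^r$, and let $\mathcal H^+$ consist of those for which the inequality is strict. Then $\rho(I)=\wrho$ if and only if every product of elements of $\mathcal H$ with at least one factor in $\mathcal H^+$ lies in $R[It]$.

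Let $J_0$ be the $R[It]$-submodule of $R[t]$ generated by $\mathcal H^+$, and put $J_{i+1}=J_i+\mathcal HJ_i$. If some $J_i$ is not contained in $R[It]$, we have found a pair with $I^{(s)}\not\subset I^r$ and $s/r>\wrho$, and finitely many further containments determine $\rho(I)$. Otherwise the $J_i$ form an ascending chain of ideals in the Noetherian ring $R[It]$. We then reach an $i$ with $J_{i+1}=J_i$, and this certifies $\rho(I)=\wrho$.
\end{proof}

Together, Theorems~\ref{thm:Main} and~\ref{thm:Algorithm} show that recognizing Noetherian symbolic Rees algebras is equivalent to the halting problem. They also show that the integer $d$ in~\eqref{eq:DD} cannot be estimated in advance.

\begin{corollary}\label{cor:NoBound}
Let $N$ be as in Theorem~\ref{thm:Main}. No computable function, defined on all finite lists of forms in $K[x_0,\ldots,x_N]$, bounds the generating degree of $R_s(P)$ whenever the list generates a prime $P$ with $R_s(P)$ Noetherian.
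\end{corollary}

\begin{proof}
Running the test from the proof of Theorem~\ref{thm:Algorithm} with $d$ equal to the bound would decide whether $R_s(P)$ is Noetherian.
\end{proof}

A normal $\Q$-factorial projective variety with finitely generated class group is called a \textit{Mori dream space} if its Cox ring is finitely generated.

\begin{corollary}\label{cor:MDS}
No algorithm decides whether a locally factorial rational projective variety of dimension $N$ and Picard number two is a Mori dream space.
\end{corollary}

\begin{proof}
Let $Y$ be the blowup of $\PP^N$ along a prime $P$ from Theorem~\ref{thm:Main}. We saw in the proof of Theorem~\ref{thm:Link} that $\cP^m=\cP^{(m)}$. Hence $\bigoplus\cP^m/\cP^{m+1}$ is a sheaf of domains, and the exceptional Cartier divisor is integral. Its complement is smooth, so $Y$ is locally factorial by Nagata's criterion, with class group $\Z^2$. The Cox ring of $Y$ is $R_s(P)[t^{-1}]$, which is finitely generated if and only if $R_s(P)$ is.
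\end{proof}

\section{Additional Remarks}\label{sec:Remarks}

\begin{remark}
Undecidability also holds over $\mathbb F_p$, if we allow inhomogeneous primes and one more variable. A prime $P$ from Theorem~\ref{thm:Main} is defined over some finite field $\mathbb F_p(\alpha)$. Let $P'$ be its preimage in $\mathbb F_p[x_0,\ldots,x_N,z]$ under $z\mapsto\alpha$. Over the algebraic closure, $P'$ is the intersection of the pairwise comaximal conjugates of $(P,z-\alpha)$. The symbolic Rees algebra of $(P,z-\alpha)$ is generated by $R_s(P)$, $z$, and $(z-\alpha)t$, and it surjects onto $R_s(P)$. So $R_s(P')$ is Noetherian if and only if $R_s(P)$ is.
\end{remark}

\begin{remark}
The primes whose symbolic Rees algebra is not Noetherian do not form a recursively enumerable set. Thus no effective list of finitely checkable obstructions accounts for all counterexamples to Cowsik's question. For instance, if ZFC is arithmetically sound, there is a homogeneous prime over $\Q$ whose symbolic Rees algebra is not Noetherian although ZFC does not prove this.
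\end{remark}

\begin{remark}
Our integer $N$ is very large, and the primes we construct have large dimension. So Theorem~\ref{thm:Main} says nothing about the two classes for which the Noetherian property has been studied most.
\end{remark}

\begin{question}
Is the Noetherian property of $R_s(I)$ decidable when $I$ defines a space monomial curve, or a finite set of points in projective space?
\end{question}

\end{document}
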